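\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}

\begin{document}
\begin{center}\LARGE{Witt vectors with coefficients and redshift for pro-$p$ groups}
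\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The fixed points of the Hill-Hopkins-Ravenel norms for the finite quotients of a pro-$p$ group $G$ assemble into a spectrum $\TR_G(R)$, which refines the $G$-typical Witt vectors with coefficients. We prove that on connective $p$-complete commutative ring spectra $\TR_G$ raises the chromatic height by exactly $\dim G$ if $G$ is $p$-adic analytic, and to infinity otherwise. In positive height the lower bound holds without any commutativity. As an application we compute the height of the covering homology of $\F_p$ along every $p$-adic analytic tower of coverings of a finite complex.
\end{abstract}

\tableofcontents

\section*{Introduction}
\phantomsection\addcontentsline{toc}{section}{Introduction}

In \cite{DKNP} Dotto, Krause, Nikolaus and Patchkoria identify the components of TR with coefficients with their Witt vectors with coefficients. Over the sphere spectrum this gives $\pi_0(N_e^{C_{p^n}}M)^{C_{p^n}}\cong W_{\langle p^n\rangle}(\Z;\pi_0M)$ for a connective spectrum $M$, and Read \cite{Read} proves the analogous formula for every finite group. One may therefore regard
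\[
\TR_Q(M):=(N_e^QM)^Q \qquad\text{and}\qquad \TR_G(M):=\lim_{U}\TR_{G/U}(M)
\]
as the Witt vectors of the spectrum $M$. Here $Q$ is finite, $G$ is profinite, and $U$ runs through its open normal subgroups. For $G=\Z_p$ this is the $p$-typical $\TR(\Sph;M)$.

The original purpose of Witt vectors is to pass from characteristic $p$ to characteristic zero: the rings $\pi_0\TR_{C_{p^n}}(H\F_p)=\Z/p^{n+1}$ are torsion, and their limit is not. The present paper determines the chromatic form of this phenomenon, for all pro-$p$ groups.

The height $\hgt(R)$ of a commutative ring spectrum is the supremum of the $m\geq0$ with $K(m)_*R\neq0$, where $K(m)$ is Morava $K$-theory at $p$ and $K(0)=H\mathbb{Q}$. It is $-1$ if there is no such $m$. For a pro-$p$ group $G$ we let $\dim G$ be its dimension if $G$ is $p$-adic analytic, and $\infty$ if it is not. The main result, proved in \S\ref{secproofs}, is the following.

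\begin{theoremA}\label{A}
For every pro-$p$ group $G$ and every non-zero connective $p$-complete commutative ring spectrum $R$,
\[\hgt\TR_G(R)=\hgt(R)+\dim G.\]
In particular $G$ is $p$-adic analytic if and only if $\TR_G(H\F_p)$ has finite height.
\end{theoremA}

For $G=\Z_p^n$ this is close to known results. Algebraic $K$-theory raises the height of a commutative ring spectrum by at most one \cite{CMNN,LMMT}, and by exactly one in non-negative height \cite{Yuan,BSY}. Carlsson, Douglas and Dundas \cite{CDD} and Rognes \cite{Rognes} proposed that the fixed points of the $n$-torus on $n$-fold iterated THH should raise it by $n$. Veen \cite{Veen} gave evidence for $H\F_p$, and Zha \cite{Zha1,Zha2} has recently established the corresponding lower bounds. For the rings treated there these imply the lower bound of Theorem \ref{A} for $\Z_p^n$, although our proof does not use them.

What is new in Theorem \ref{A} is that $G$ is arbitrary. The answer cannot be found by iterating the case of $\Z_p$, since the finite quotients of an open subgroup of $SL_2(\Z_p)$ have unbounded derived length. Nor is it given by the abelian subgroups of $G$: in this example they have dimension at most one, and the height goes up by three.

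We deduce Theorem \ref{A} from a statement on finite groups. The rank of a finite $p$-group is the largest $r$ such that $(\Z/p)^r$ is a subquotient. Let $\GG$ be a non-empty collection of finite $p$-groups. If their ranks are unbounded we set $\dim\GG=\infty$. Otherwise $\dim\GG$ is the largest $d$ such that, for every $L$, the group $(\Z/p^L)^d$ is a subquotient of a member of $\GG$. We write $\TR_\GG(M)=\prod_{Q\in\GG}\TR_Q(M)$.

\begin{theoremA}\label{B}
For $R$ as in Theorem \ref{A} and every $\GG$, we have $\hgt\TR_\GG(R)=\hgt(R)+\dim\GG$.
\end{theoremA}

Since norms are universal, this bounds the redshift of all actions of $p$-groups. If each $Q\in\GG$ acts on a commutative ring spectrum $C_Q$ which receives a non-equivariant ring map from $R$, then $\prod_QC_Q^{hQ}$ has height at most $\hgt(R)+\dim\GG$.

The upper bound is proved in \S\ref{secupper}. We first extend the equaliser formula for TR of \cite{NS,DKNP} from cyclic groups to groups of bounded rank, which reduces the problem to homotopy fixed points. We then prove a local-to-global principle: if a small power of $v_m$ vanishes for the subgroup generated by the elements of moderate order, then a fixed larger power vanishes for the whole group. It rests on Symonds' finiteness theorem for cohomology rings \cite{Symonds}. In the limit these subgroups are virtually abelian, and for them the bound follows from algebraic $K$-theory.

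The lower bounds are proved in \S\ref{seclower}. In positive height they come from an estimate on power operations, in the spirit of \cite{Hahn,BSY}, which needs no commutativity of $R$.

\begin{theoremA}\label{C}
Let $R$ be a connective homotopy associative ring spectrum with $K(h)_*R\neq0$ for some $h\geq1$. Then $K(m)_*\TR_G(R)\neq0$ for every pro-$p$ group $G$ and every integer $m$ with $h\leq m\leq h+\dim G$.
\end{theoremA}

In \S\ref{seccover} we apply these results to covering homology, which is built from the Loday construction $\Lambda$ of Brun, Carlsson and Dundas \cite{BCD}.

\begin{theoremA}\label{D}
Let $Y$ be a connected finite complex and $\pi_1Y\to G$ a homomorphism with dense image to a $p$-adic analytic pro-$p$ group. Let $Y_U\to Y$ be the covering with group $G/U$. Then $\lim_U(\Lambda_{Y_U}H\F_p)^{G/U}$, formed along the restriction maps, has height $\dim G-1$.
\end{theoremA}

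For the $n$-torus this is the spectrum $\TR^{(n)}(\F_p)$ of \cite{CDD}, but the theorem applies equally to congruence towers of hyperbolic manifolds.

\section{The $G$-typical TR}

In this section we translate the height of $\TR_G(R)$ into the growth of certain integers attached to the finite quotients of $G$. Commutative ring spectra are $E_\infty$, whereas ring spectra need only be homotopy associative. A spectrum is pointed if it comes with a class $\eta\in\pi_0$, and ring spectra are pointed by their unit. We often use that a ring spectrum is $K(m)$-acyclic as soon as it receives a pointed map from a $K(m)$-acyclic spectrum.

\subsection{Fixed points of norms}

We recall the properties of the norm that we need from \cite{HHR,BDS}. The functor $N_e^Q$ from spectra to genuine $Q$-spectra is symmetric monoidal, and the underlying spectrum with $Q$-action of $N_e^QM$ is $M^{\wedge Q}$. Its restriction to a subgroup $J$ is $N_e^J(M^{\wedge Q/J})$. Its geometric fixed points $\Phi^JN_e^QM$ are $M^{\wedge Q/J}$, with the permutation action of the Weyl group $W_QJ$. For normal $J$ they are $N_e^{Q/J}M$ as a genuine spectrum, and this defines the restriction maps $\TR_Q(M)\to\TR_{Q/J}(M)$ along which $\TR_G$ is formed. All these spectra are pointed if $M$ is.

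By isotropy separation, $\TR_Q(M)$ has a finite filtration whose quotients are
\begin{equation}\label{isotropy}
(M^{\wedge Q/J})_{hW_QJ},
\end{equation}
one for every conjugacy class of subgroups. Hence $\TR_Q$ preserves $K(m)$-acyclic spectra, connective spectra, and the connectivity of maps between connective spectra.

If $Q$ acts on a commutative ring spectrum $C$, the counit $C^{\wedge Q}\to C$ is an equivariant ring map. Thus any pointed map of spectra $M\to C$ induces a pointed map
\begin{equation}\label{universal}
\TR_Q(M)\longrightarrow (C^{\wedge Q})^{hQ}\longrightarrow C^{hQ}.
\end{equation}

\subsection{Nilpotence exponents}

For $m\geq1$ let $E$ be the Lubin-Tate spectrum of the Honda formal group of height $m$ over $\F_p$, and $e$ its connective cover. These are commutative ring spectra with $e_*=\Z_p[[u_1,\dots,u_{m-1}]][u]$ and $|u|=2$. We set $u_0=p$, $u_m=1$ and $v_i=u_iu^{p^i-1}$, and we orient $e$ so that its $p$-series is
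\begin{equation}\label{pseries}
[p](t)=v_0t+_Fv_1t^p+_F\dots+_Fv_mt^{p^m}.
\end{equation}
Quotients of $e$ or $E$ by regular sequences are associative algebras over them \cite{Ang}. We let
\[k=e/(u_0,\dots,u_{m-1})\qquad\text{and}\qquad K=k[u^{-1}],\]
so that $k_*=\F_p[u]$ and every $K$-module is a sum of shifts of $K(m)$.

A commutative $e$-algebra $B$ is $K(m)$-acyclic if and only if $u$ is nilpotent in $\pi_*(k\wedge_eB)$. Indeed $u$ acts invertibly and $u_0,\dots,u_{m-1}$ act nilp otently on $K(m)_*B$, so $B$ is acyclic if and only if $K\wedge_eB$ is.

\begin{defn}
For a finite $p$-group $Q$ and a pointed spectrum $M$, we let $\nu_m(Q;M)$ be the least $N\geq0$ such that $u^N\eta=0$ in $k_*\TR_Q(M)$, or $\infty$ if there is none.
\end{defn}

A pointed map $M\to M'$ gives $\nu_m(Q;M)\geq\nu_m(Q;M')$.

\begin{lemma}\label{criterion}
Let $R$ be a connective ring spectrum and $m\geq1$.
\begin{enumerate}[label=(\roman*)]
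\item $\TR_\GG(R)$ is $K(m)$-acyclic if and only if $\nu_m(-;R)$ is bounded on $\GG$.
\item If $Q'$ is a subquotient of $Q$, then $\nu_m(Q';R)\leq\nu_m(Q;R)$.
\item Let $\GG$ consist of the finite quotients $G/U$ of a pro-$p$ group. If $\TR_G(R)$ is $K(m)$-acyclic then so is $\TR_\GG(R)$, and the converse holds if $G$ is countably based. This is also true for $m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectrum $k$ is connective with finitely many cells in each dimension, so $k\wedge-$ commutes with products of connective spectra. This gives (i). For (ii) we use the restriction maps for quotients, and for subgroups the pointed map $\TR_Q(R)\to\TR_J(R^{\wedge Q/J})\to\TR_J(R)$. In (iii), a power of $u$ (for $m=0$, a positive integer) which vanishes for $\TR_G(R)$ vanishes for every $\TR_{G/U}(R)$. Conversely, the limit of a tower is the fibre of a self-map of the product.
\end{proof}

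\section{The upper bound}\label{secupper}

Throughout this section $R$ is a connective $p$-local commutative ring spectrum of finite height $h$, and $m\geq1$ is an integer greater than $h$. Our goal is the following.

\begin{theorem}\label{upper}
If $m>h+\dim\GG$, then $\nu_m(-;R)$ is bounded on $\GG$.
\end{theorem}

We will compare $\nu_m$ with its analogue for homotopy fixed points.

\begin{defn}
For a finite $p$-group $\Gamma$, we let $\beta(\Gamma)$ be the least $N$ such that $u^N=0$ in $\pi_*(k\wedge R^{\wedge\Gamma})^{h\Gamma}$.
\end{defn}

We have $\beta(\Gamma)\leq\nu_m(\Gamma;R)$, and this is finite by \eqref{isotropy}. Suppose that $\Gamma$ acts on a commutative ring spectrum $C$ which receives a non-equivariant map of commutative rings from $R$. Then there is an equivariant ring map $R^{\wedge\Gamma}\to C$, so $u^{\beta(\Gamma)}=0$ in $\pi_*(k\wedge C)^{h\Gamma}$.

\subsection{An equaliser formula for groups of bounded rank}

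Recall that a genuine spectrum $X$ is complete for a family of subgroups $\FF$ if $X\to F(E\FF_+,X)$ is an equivalence. Equivalently, there are no non-zero maps to $X$ from spectra which restrict to zero on all members of $\FF$. The next lemma replaces the Tate orbit lemma of \cite{NS}.

\begin{lemma}\label{tateorbit}
Let $\Gamma$ be a finite $p$-group acting on a connective spectrum $Z$ whose homotopy groups are killed by $p$. Then $E\Gamma_+\wedge Z$ is complete for the family of elementary abelian subgroups.
\end{lemma}

\begin{proof}
The fixed points of $E\Gamma_+\wedge Z$ are homotopy orbits, so it is the limit of the $E\Gamma_+\wedge\tau_{\leq n}Z$. Complete spectra are closed under limits and extensions, so we may assume that $Z$ has a single homotopy group. Then $E\Gamma_+\wedge Z$ is a module over $F(E\Gamma_+,H\F_p)$. This ring is nilpotent for the family of elementary abelian subgroups \cite{Carlson,MNN2}, and therefore all its modules are complete.
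\end{proof}

Let $Q$ be a finite $p$-group and $\FF_a$ the family of its subgroups of order at most $p^a$. For a genuine $Q$-spectrum $X$ we write
\[X_a=\widetilde E\FF_{a-1}\wedge X\qquad\text{and}\qquad X_a^b=F((E\FF_b)_+,X_a),\]
so that $X_0=X$, and $X_a=0$ for large $a$. The cofibre of $(E\FF_{a-1})_+\to(E\FF_a)_+$ is
\begin{equation}\label{layer}
\bigvee_{(J),\ |J|=p^a}Q_+\wedge_{N_QJ}\big((EW_QJ)_+\wedge\widetilde E[J]\big),
\end{equation}
where the fixed points of $\widetilde E[J]$ are $S^0$ for the subgroups containing $J$, and contractible for the others.

\begin{prop}\label{equaliser}
Suppose that $Q$ has rank at most $r$, and that every $\Phi^JX$ is connective with homotopy groups killed by $p$. Then
\[
X\simeq eq\Big(\xymatrix{\prod_{a\geq0}X_a^{a+r}\ar@<.5ex>[r]\ar@<-.5ex>[r]&\prod_{a\geq0}X_{a+1}^{a+r}}\Big),
\]
where the two maps have components $X_a^{a+r}\to X_{a+1}^{a+r}$ and $X_{a+1}^{a+1+r}\to X_{a+1}^{a+r}$.
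\end{prop}

\begin{proof}
The functor $\Phi^J$ to genuine $W_QJ$-spectra has the right adjoint $\Psi_J(Y)=Q_+\wedge_{N_QJ}(\widetilde E[J]\wedge Y)$. By \eqref{layer} the fibre of $X_a\to X_{a+1}$ is the sum of the spectra $\Psi_J((EW_QJ)_+\wedge\Phi^JX)$ with $|J|=p^a$. An elementary abelian subgroup of $W_QJ$ has order at most $p^r$, so its preimage lies in $\FF_{a+r}$. By adjunction and Lemma \ref{tateorbit}, this fibre is $\FF_{a+r}$-complete. Hence $X_a$ is the pullback of
\[X_a^{a+r}\longrightarrow X_{a+1}^{a+r}\longleftarrow X_{a+1}.\]
The right-hand map factors through $X_{a+1}^{a+1+r}$, and the resulting iterated pullback is the equaliser of the statement.
\end{proof}

\begin{cor}\label{genuineborel}
Suppose that $Q$ has rank at most $r$ and that $\beta(\Gamma)\leq N$ for all its subquotients $\Gamma$. Then $\nu_m(Q;R)\leq(2r+1)N$.
\end{cor}

\begin{proof}
We apply Proposition \ref{equaliser} to $X=k\wedge N_e^QR$. Filtering $E\FF_b$ by the $E\FF_i$ gives a filtration of $(X_a^b)^Q$. By \eqref{layer} its $i$-th quotient is a sum of spectra
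\[\big(F(\widetilde E[J],X_a)^J\big)^{hW_QJ},\qquad |J|=p^i.\]
These vanish for $i<a$, since then $X_a$ restricts to zero on $J$. In general $F(\widetilde E[J],X_a)$ is a module over $\widetilde E[J]\wedge X$. The displayed spectrum is therefore a module over $(k\wedge R^{\wedge Q/J})^{hW_QJ}$, and $u^N$ kills its homotopy groups. It follows that $u^{(r+1)N}$ and $u^{rN}$ kill the homotopy groups of the $Q$-fixed points of the first and second product, respectively.
\end{proof}

\subsection{Virtually abelian groups}

Here we use algebraic $K$-theory, which we denote by $K^{\rm alg}$. If a $p$-local commutative ring spectrum $C$ is $K(j)$-acyclic for some $j\geq0$, then $K^{\rm alg}(C)$ is $K(j+1)$-acyclic, by Hahn's theorem \cite{Hahn} and the purity theorem of \cite{CMNN,LMMT}. For an action of the circle $\T$ on $C$, the trace and the universal property of THH give ring maps $K^{\rm alg}(C)\to\THH(C)^{h\T}\to C^{h\T}$. By induction, for any action of $\T^d$,
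\begin{equation}\label{torus}
K(j)_*C=0\quad\Longrightarrow\quad K(j+d)_*(C^{h\T^d})=0.
\end{equation}

\begin{lemma}\label{virtab}\
\begin{enumerate}[label=(\roman*)]
\item If $m>h+d$, then $\beta$ is bounded on the abelian $p$-groups of rank at most $d$.
\item Let $\Gamma'_n\leq\Gamma_n$ be a sequence of normal subgroups of bounded index. If $\beta(\Gamma_n')$ is bounded, then so is $\beta(\Gamma_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a finite $p$-subgroup $A\leq\T^d$, let $C_A$ be the coinduction of $R^{\wedge A}$ to $\T^d$. Its underlying spectrum is the limit of a local system with fibre $R^{\wedge A}$ on the torus $\T^d/A$. Hence $C=\prod_AC_A$ has a finite filtration whose quotients are $R$-modules, and it is $K(m-d)$-acyclic. By \eqref{torus} the ring $C^{h\T^d}=\prod_A(R^{\wedge A})^{hA}$ is $K(m)$-acyclic. A power of $u$ which vanishes in its $k$-homology vanishes in every $\pi_*(k\wedge R^{\wedge A})^{hA}$.

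(ii) We may assume that all the $\Gamma_n/\Gamma_n'$ are identified with one group $H$. Then $H$ acts on the commutative $e$-algebra $B=\prod_n(e\wedge R^{\wedge\Gamma_n})^{h\Gamma_n'}$. Since $k$ is a finite $e$-module, $k\wedge_e-$ commutes with limits, so $B$ is $K(m)$-acyclic by assumption. By \eqref{isotropy} and \eqref{universal} so is $B^{hH}$. Thus $u$ is nilpotent in $k\wedge_eB^{hH}=\prod_n(k\wedge R^{\wedge\Gamma_n})^{h\Gamma_n}$.
\end{proof}

\subsection{The local-to-global principle}

For a finite $p$-group $\Gamma$ we define normal subgroups $\Omega_i=\Omega_i(\Gamma)$ as follows. We set $\Omega_0=1$, and we let $\Omega_{i+1}/\Omega_i$ be the subgroup of $\Gamma/\Omega_i$ generated by its elements of order $p$.

The algebraic input for the next result is deferred to the appendix, Lemma \ref{inflation}. It provides an integer $c\geq1$, depending only on $p$ and $r$, such that for $\Gamma$ of rank at most $r$ the inflation
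\[H^s(\Gamma/\Omega_1;V)\longrightarrow H^s(\Gamma;V)\]
is zero for all $s>c$ and all $\F_p[\Gamma/\Omega_1]$-modules $V$.

\begin{prop}\label{local}
Let $\Gamma$ have rank at most $r$. If $\beta(\Omega_L(\Gamma))\leq N$ for some $L>(c+1)N$, then $\beta(\Gamma)\leq(c+1)N$.
\end{prop}

\begin{proof}
Put $a=(c+1)N$, $\bar k=k/u^{a+1}$ and $C=R^{\wedge\Gamma}$. Let $Z$ be the $c$-skeleton of a contractible free $\Gamma/\Omega_L$-complex of finite type, and let $\widetilde Z$ be the cofibre of $Z_+\to S^0$. Non-equivariantly $\widetilde Z$ is a wedge of $(c+1)$-spheres. The homotopy groups of $\bar k\wedge\widetilde Z$ are therefore $\F_p$-vector spaces concentrated in $a+1$ degrees, all greater than $c$.

For $i\leq L$ the Postnikov tower filters $\pi_0(\bar k\wedge\widetilde Z)^{h\Gamma/\Omega_i}$ by subquotients of the $a+1$ groups $H^s(\Gamma/\Omega_i;\pi_s(\bar k\wedge\widetilde Z))$. By Lemma \ref{inflation}, inflation from $\Gamma/\Omega_{i+1}$ to $\Gamma/\Omega_i$ strictly raises this filtration. As $L\geq a+1$, the inflation
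\[\pi_0(\bar k\wedge\widetilde Z)^{h\Gamma/\Omega_L}\longrightarrow\pi_0(\bar k\wedge\widetilde Z)^{h\Gamma}\]
is zero. The image of $1\in\pi_0\bar k^{h\Gamma}$ in the target is an inflated class, so $1$ lifts to $\pi_0(\bar k\wedge Z_+)^{h\Gamma}$. Consequently $1\in\pi_0(\bar k\wedge C)^{h\Gamma}$ lifts to $\pi_0(\bar k\wedge C\wedge Z_+)^{h\Gamma}$.

The cells of $Z$ filter the last spectrum in $c+1$ steps by sums of shifts of $(\bar k\wedge C)^{h\Omega_L}$, whose homotopy groups are killed by $u^N$. So $u^a$ kills the lift, and $u^a=0$ in $\pi_*(\bar k\wedge C)^{h\Gamma}$. This means that $u^a=u^{a+1}y$ for some $y$ in the ring $\pi_*(k\wedge C)^{h\Gamma}$. Since $u$ is central and nilpotent in this ring, $1-uy$ is a unit and $u^a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $r$ bound the ranks in $\GG$, and let $d=\dim\GG$. We may close $\GG$ under subquotients without changing $r$ or $d$. By Corollary \ref{genuineborel} it is then enough to show that $\beta$ is bounded on $\GG$.

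Suppose that $\beta(\Gamma_n)\to\infty$ for a sequence in $\GG$. Each $\Gamma_n$ has a powerful normal subgroup of index bounded in terms of $p$ and $r$ \cite[Theorem 2.13]{DDMS}. By Lemma \ref{virtab}(ii) we may thus assume that the $\Gamma_n$ are powerful. By Lemma \ref{limit} we may further assume that, for each $L$ and all large $n$, the group $\Omega_L(\Gamma_n)$ embeds in one fixed $p$-group $\Omega_\infty$, which has a normal subgroup $(\Z/p^\infty)^{d'}$ of finite index with $d'\leq d$.

By both parts of Lemma \ref{virtab}, $\beta$ is bounded by some $N$ on the finite subgroups of $\Omega_\infty$. Now Proposition \ref{local}, with $L=(c+1)N+1$, gives $\beta(\Gamma_n)\leq(c+1)N$ for all large $n$. This is a contradiction.
\end{proof}

\section{The lower bounds}\label{seclower}

By Lemma \ref{criterion}(ii), only the groups $(\Z/p^L)^d$ for growing $L$ and $(\Z/p)^r$ for growing $r$ need to be considered. We write $A_L=(\Z/p^L)^d$.

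\subsection{Positive height}

\begin{prop}\label{positive}
Let $h,d\geq1$ and $m=h+d$. Let $M$ be a connective pointed spectrum with $\eta\neq0$ in $K(h)_*M$. Then $\nu_m(A_L;M)$ is unbounded in $L$.
\end{prop}

\begin{proof}
Suppose that $\nu_m(A_L;M)\leq N$ for all $L$. We first reduce to the case where $M$ is finite. Let $k(h)$ be connective Morava $K$-theory. The image of $k(h)_*M$ in $K(h)_*M$ is a torsion-free $\F_p[v_h]$-module in non-negative degrees. It is therefore free, and $\eta$ is part of a basis. By the universal coefficient theorem there is a pointed map $M\to k(h)$, so we may replace $M$ by $k(h)$. Since $\TR_{A_L}$ preserves the connectivity of maps, we may then replace it by a finite $(2N+1)$-skeleton, independently of $L$.

Consider the $E$-algebras
\[E'=E/(u_0,\dots,u_{h-1})\qquad\text{and}\qquad E''=E/(u_i\mid 0\leq i<m,\ i\neq h).\]
We claim that there is a map $\lambda\colon M\to E'$ with $\lambda\eta=u_h^b$ for some $b\geq0$. Let $B(h)=v_h^{-1}BP/(p,\dots,v_{h-1})$. For finite $X$ the $B(h)^*$-module $B(h)^*X$ is free, of rank the dimension of $K(h)^*X$ \cite{JW}. Counting ranks in the long exact sequence of $\Sph\to M\to M/\Sph$ shows that the boundary of $1\in B(h)^*(\Sph)$ is torsion, and hence zero. So $1$ extends over $M$, and we obtain $\lambda$ by clearing denominators and mapping to $E'$.

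Now fix $A=A_L$. The $A$-fold smash power over $E$ of $\lambda$ is an equivariant map $E\wedge M^{\wedge A}\to(E')^{\wedge_EA}$. It takes $\eta$ to $P(u_h)^b$, where $P\colon E^0\to E^0(BA)$ is the power operation. Let us form the $E^{hA}$-algebra
\[B=\big(E''\wedge_E(E')^{\wedge_EA}\big)^{hA}.\]
The assumption implies that $\eta=0$ in $\pi_0(K\wedge M^{\wedge A})^{hA}$. Since $K=E''/u_h$, it follows that
\begin{equation}\label{divisible}
P(u_h)^b=u_hy\qquad\text{for some }y\in\pi_0B.
\end{equation}

We need two properties of $B$. Let $\underline E=F(EA_+,E)$ and $\Phi=\Phi^A\underline E$. Then $\pi_0\Phi=E^0(BA)[\epsilon^{-1}]$, where $\epsilon=\prod_{\chi\neq1}x_\chi$ is the product of the Euler classes $x_\chi\in E^0(BA)$ of the non-trivial characters. The multiplication $N_e^AE\to\underline E$ induces a ring map $\varphi\colon E\to\Phi$ on geometric fixed points, which is $P$ on $\pi_0$. Since $E'$ is a finite $E$-module, $\underline E\wedge_{N_e^AE}N_e^AE'$ is a compact $\underline E$-module. It is therefore Borel complete, with underlying object $(E')^{\wedge_EA}$. Thus $\pi_0B$ is finitely generated over the noetherian ring $E^0(BA)$, and
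\begin{equation}\label{koszul}
B[\epsilon^{-1}]\simeq\Phi/\big(u_i,\varphi(u_j)\mid 0\leq i<m,\ i\neq h,\ 0\leq j<h\big).
\end{equation}

Let $\mathcal O$ be the valuation ring of an algebraic closure of $\F_p((u_h))$, with $\val(u_h)=1$. We make it an $E^0$-algebra by sending $u_i$ to zero for $i\neq h,m$. The $p$-series becomes $u_hx^{p^h}+_Fx^{p^m}$. Its Newton polygon shows that the $p^L$-torsion points form a group $(\Z/p^L)^d$, and that the points of order $p^j$ have valuation $p^{-m(j-1)}/(p^m-p^h)$ for $j\geq1$. A basis of this group defines an $E^0$-algebra map $\theta\colon E^0(BA)\to\mathcal O$, and
\[
\val\theta(\epsilon)=\sum_{j=1}^L(p^{dj}-p^{d(j-1)})\frac{p^{-m(j-1)}}{p^m-p^h}=\frac{1-p^{-hL}}{p^h-1}.
\]
In particular $\theta$ extends to a map from $\pi_0\Phi$ to the fraction field.

The canonical map $E\to\Phi$ and $\varphi$ give two complex orientations of $\Phi$, with strictly isomorphic formal group laws. Therefore $\varphi(v_j)\in(v_0,\dots,v_{h-1})$ for $j<h$, and $\varphi(v_h)\equiv v_h$ modulo this ideal. The first statement shows that $\theta$ kills all the elements listed in \eqref{koszul}. By Nakayama's lemma the localisation of $B$ at $\ker\theta$ is non-zero, so the kernel of $E^0(BA)\to\pi_0B$ lies in $\ker\theta$. The element $y$ of \eqref{divisible} satisfies a monic equation over $E^0(BA)$. Multiplying it by a power of $u_h$ and applying $\theta$ shows that $\theta(P(u_h))^b/u_h$ is integral over $\mathcal O$. Thus
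\[b\cdot\val\theta(P(u_h))\geq1.\]

On the other hand the norm of $u$ is a Thom class for the complex regular representation, so $\varphi(u)$ is $\epsilon u$ times a unit of $E^0(BA)$. Since $v_h=u_hu^{p^h-1}$, the congruence for $\varphi(v_h)$ gives
\[\val\theta(P(u_h))=1-(p^h-1)\val\theta(\epsilon)=p^{-hL}.\]
Hence $b\geq p^{hL}$ for every $L$, which is absurd.
\end{proof}

\subsection{Heights $-1$ and $0$}

The estimate above gains nothing when $h=0$. We use instead Yuan's idea \cite{Yuan} that the residual action of a torus undoes the blueshift of a Tate construction. The device of inverting a Moore determinant also appears in \cite{Zha2}.

\begin{lemma}\label{testring}
Let $m\geq1$ and $T=\T^{m+1}$. There is a commutative ring spectrum $C$ with $T$-action such that $p=0$ in $\pi_0C$ and $K(m)_*(C^{hT})\neq0$.
\end{lemma}

\begin{proof}
Let $S=e^{hT}$, so that $S_*=e_*[[t_0,\dots,t_m]]$ with $|t_j|=-2$, and put $s_j=[p](t_j)$. By \eqref{pseries} we can write $[p](t)=\sum_{i=0}^mv_it^{p^i}g_i(t)$, where the $g_i$ are homogeneous of degree zero with constant term $1$. For degree reasons $g_i\equiv1$ modulo $u$. Let
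\[\Delta=\det\big(t_j^{p^i}g_i(t_j)\big)_{0\leq i,j\leq m}\in S_*.\]
Modulo $(p,u)$ this is the Moore determinant, a non-zero element of $\F_p[t_0,\dots,t_m]$. By Cramer's rule $p\Delta\in(s_0,\dots,s_m)$.

The ring $e^{hT[p]}$ has a residual action of $T/T[p]\cong T$, with homotopy fixed points $S$ and Euler classes $s_j$. We let $C=e^{hT[p]}[\Delta^{-1}]$, with the induced action. The $s_j$ vanish in $\pi_*C$, and hence so does $p$.

The map $S[\Delta^{-1}]\to C^{hT}$ is an equivalence modulo $(s_0,\dots,s_m)$, since both sides become $C$ by the Gysin sequences. Each $s_j$ lies in $(p,u)$, so it acts nilpotently on any quotient by $(u_0,\dots,u_{m-1},u^N)$. The map is therefore also an equivalence modulo the latter sequence, and
\[\pi_*(k/u^N\wedge_eC^{hT})\cong\big(\F_p[u,t_0,\dots,t_m]/u^N\big)[\Delta^{-1}].\]
Here $\Delta$ is a non-zero-divisor before it is inverted, so $u^{N-1}\neq0$. As $N$ is arbitrary, $u$ is not nilpotent in $\pi_*(k\wedge_eC^{hT})$.
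\end{proof}

\begin{prop}\label{low}
The exponents $\nu_{d-1}(A_L;H\F_p)$ for $d\geq2$, and $\nu_d(A_L;H\Z_p)$ for $d\geq1$, are unbounded in $L$.
\end{prop}

\begin{proof}
Suppose that $\T^d$ acts on a $p$-complete commutative ring spectrum $C'$ which receives a pointed map from a connective ring spectrum $R$. If $\nu_m(A_L;R)$ is bounded, then $\prod_L(C')^{hA_L}$ is $K(m)$-acyclic by Lemma \ref{criterion}(i) and \eqref{universal}. So is then $(C')^{h\T^d}\simeq\lim_L(C')^{hA_L}$.

Let $C$ be as in Lemma \ref{testring}. By the Hopkins-Mahowald theorem $H\F_p$ is the free $E_2$-ring with $p=0$ (see \cite{MNN1}), so there is an $E_2$-map $H\F_p\to C$. Taking $m=d-1$ and $C'=C$ proves the first claim. For the second we take $m=d$ and $C'=C^{h\T}$ for one of the circle factors, with the pointed map
\[H\Z_p=\tau_{\geq0}\TC(\F_p)\longrightarrow\THH(\F_p)^{h\T}\longrightarrow\THH(C)^{h\T}\longrightarrow C^{h\T}.\qedhere\]
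\end{proof}

\subsection{Unbounded rank}

\begin{prop}\label{elementary}
For every $m\geq1$, the exponent $\nu_m((\Z/p)^r;H\F_p)$ is unbounded in $r$.
\end{prop}

\begin{proof}
Fix $N$ and put $\bar k=k/u^{N+1}$. The spectra $I^j=\Tot(\tau_{\geq j}H\F_p^{\wedge\bullet+1})$ form a filtered commutative ring spectrum, with $I^0=\Sph^\wedge_p$ and $I^0/I^1=H\F_p$. The homotopy groups of $I^j$ are computed by the part of the Adams spectral sequence of the sphere in internal degrees at least $j$. Each positive stem of the $E_2$-term is finite \cite{Adams}, so $\tau_{\leq2N}I^j=H(p^j\Z_p)$ for large $j$. Since $\bar k$ is $2N$-truncated and killed by a power of $p$, we can fix $j\geq2$ such that the unit of $\bar k$ factors through $I^0/I^j$.

Let $Q=(\Z/p)^r$. The spectrum $H\F_p^{\wedge Q}$ is the total cofibre of the cube
\[S\longmapsto(I^1)^{\wedge S}\wedge(I^0)^{\wedge Q\setminus S},\qquad S\subseteq Q.\]
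This cube maps equivariantly to the cube $S\mapsto I^{|S|}$, and from there to the cube with value $\bar k$ for $|S|<j$ and zero otherwise. Let $Z$ be the nerve of the poset of subsets with $0<|S|<j$, and $\widetilde Z$ the cofibre of $Z_+\to S^0$. On total cofibres we obtain a pointed equivariant map $H\F_p^{\wedge Q}\to\bar k\wedge\widetilde Z$. If $\nu_m(Q;H\F_p)\leq N$, then $u^N$ vanishes in $\pi_*(\bar k\wedge\widetilde Z)^{hQ}$, and so it lies in the image of
\begin{equation}\label{collapse}
\pi_*(\bar k\wedge Z_+)^{hQ}\longrightarrow\pi_*\bar k^{hQ}\longrightarrow\pi_*\bar k.
\end{equation}
As $u^N\neq0$ in $\pi_*\bar k$, it suffices to show that \eqref{collapse} is zero for large $r$.

The finite $Q$-complex $Z$ has dimension less than $j$, and its isotropy groups have order less than $j$. Write $Q=H\times H'$ with $|H'|=p^j$. The $H$-complex $Z/H'$ satisfies the same two bounds. For a spectrum $X$ consider the natural map
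\[\sigma\colon(X\wedge Z_+)^{hQ}\longrightarrow(X\wedge Z_+)^{hH}\longrightarrow(X\wedge(Z/H')_+)^{hH}.\]
Suppose first that $Z$ is replaced by a single orbit $Q/J$ with $|J|<j$. The middle term is then a sum of $[Q:HJ]$ summands, permuted transitively by $H'$. On homotopy groups the first map lands in the $H'$-invariants and the second is $H'$-invariant. So the image of $\sigma$ consists of multiples of $[Q:HJ]$, which is divisible by $p$.

Now filter $\bar k\wedge Z_+$ by the Postnikov tower of $\bar k$ and the skeleta of $Z$, in $(N+1)j$ steps. We have just seen that $\sigma$ is zero on the homotopy groups of the filtration quotients. If $r\geq(N+1)j^2$ we can iterate $\sigma$ a total of $(N+1)j$ times, and the composite is zero on homotopy groups. The map \eqref{collapse} factors through this composite.
\end{proof}

\subsection{The height of $\TR_G$}\label{secproofs}

\begin{proof}[Proof of Theorem \ref{B}]
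Let $h=\hgt(R)$ and $d=\dim\GG$. There is a ring map $\TR_\GG(R)\to R$, so the height is at least $h$, and we may assume that $h$ is finite. Since $R$ is non-zero, connective and $p$-complete, $1\notin p\pi_0R$, and there is a pointed map $R\to H\F_p$. If $d=\infty$ the theorem follows from Proposition \ref{elementary} and Lemma \ref{criterion}.

If $d=0$ the groups in $\GG$ have bounded rank and exponent, and hence bounded order (see the appendix). Then $\TR_\GG(R)$ is an algebra over a finite product of rings $\TR_Q(R)$, and it has height $h$ by \eqref{isotropy}.

Suppose that $1\leq d<\infty$. The height is at most $h+d$ by Theorem \ref{upper}. For the opposite inequality we use Lemma \ref{criterion} and distinguish three cases. If $h\geq1$ we apply Proposition \ref{positive}.

If $h=0$, then $p$ is not nilpotent and lies in the Jacobson radical of $\pi_0R$, so $p^i\notin p^{i+1}\pi_0R$ for all $i$. The map $\Z_{(p)}\to\pi_0R$ is thus pure. As $\Z_p$ is pure-injective there is a pointed map $R\to H\Z_p$, and we apply Proposition \ref{low}.

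If $h=-1$ and $d\geq2$ we apply Proposition \ref{low} to $R\to H\F_p$. If $h=-1$ and $d=1$, there are pointed maps $\TR_\GG(R)\to\TR_{C_{p^L}}(H\F_p)$ for all $L$. The components of the target are $\Z/p^{L+1}$ (see \cite{DKNP}), so the unit of $\TR_\GG(R)$ has infinite order.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
Let $\GG$ consist of the finite quotients of $G$. By Lemma \ref{dimension} we have $\dim\GG=\dim G$, and $G$ is countably based if this is finite. Theorem \ref{A} now follows from Theorem \ref{B} and Lemma \ref{criterion}(iii).

In Theorem \ref{C} the case $m=h$ is given by the ring map $\TR_G(R)\to R$. If $h<m\leq h+\dim G<\infty$, we apply Proposition \ref{positive} with $d=m-h$. If $\dim G=\infty$ we apply Proposition \ref{elementary}, using the pointed map $R\to k(h)\to H\F_p$ from the proof of Proposition \ref{positive}. In both cases we conclude by Lemma \ref{criterion}.
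\end{proof}

\section{Covering homology}\label{seccover}

Let $X$ be a degreewise finite simplicial set with a free action of $Q$. The Loday construction $\Lambda_XR$ of \cite{BCD,BDS} is the genuine $Q$-equivariant commutative ring spectrum which realises the smash powers $R^{\wedge X_q}\simeq N_e^Q(R^{\wedge X_q/Q})$. We show that for $R=H\F_p$ its top chromatic layer does not depend on $X$.

\begin{prop}\label{loday}
Let $d\geq2$ and $m=d-1$. For every $L$ let $X_L$ be a non-empty, degreewise finite, free simplicial $A_L$-set. Then the inclusions of an orbit of vertices induce a $K(m)$-equivalence
\[\prod_L\TR_{A_L}(H\F_p)\longrightarrow\prod_L(\Lambda_{X_L}H\F_p)^{A_L}.\]
\end{prop}

\begin{proof}
We use the exponent $\beta$ for $R=H\F_p$. By Lemma \ref{virtab}(i) it is bounded by some $N$ on the abelian groups of rank at most $d-1$. We first claim that
\begin{equation}\label{growth}
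\beta(A)\leq(2N+1)|A|^{m/d}
\end{equation}
for abelian $A$ of rank at most $d$. Choose a character $\chi$ of order $p^j\leq|A|^{1/d}$ whose kernel $A'$ has rank at most $d-1$, and let $t$ be its Euler class. The cofibre of $t$ on $(k\wedge H\F_p^{\wedge A})^{hA}$ is an extension of two shifts of the $A'$-homotopy fixed points. Hence $u^{2N}$ is a multiple of $t$. Since $0=[p^j](t)=u^{p^{mj}-1}t^{p^{mj}}$, this proves \eqref{growth}.

Next let $M$ be a $1$-connective $H\F_p$-module. We filter $k\wedge\TR_A(M)$ as in \eqref{isotropy}, by the index of $J$. The part where the index is at least $p^i$ is $p^i$-connective. By \eqref{growth} the homotopy groups of the quotient for index $p^i$ are killed by $u^{b_i}$, where $b_i=\lceil(2N+1)p^{im/d}\rceil$. Given $n$, since $m<d$ there is an $i$ with
\[n+2(b_0+\dots+b_{i-1})<p^i.\]
Then $u^{b_0+\dots+b_{i-1}}$ kills $k_n\TR_A(M)$, independently of $A$ and $M$. Any product of sums of such spectra $\TR_A(M)$ is therefore $K(m)$-acyclic.

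A non-empty smash power of $H\F_p$ splits as $H\F_p\vee M$, where $M$ is a $1$-connective $H\F_p$-module. The distributive law for norms \cite{HHR} gives
\[\TR_A(H\F_p\vee M)\simeq\TR_A(H\F_p)\vee\bigvee_{[S]}\TR_{J}\big(M^{\wedge S/J}\wedge H\F_p^{\wedge(A\setminus S)/J}\big),\]
where $[S]$ runs through the orbits of non-empty subsets of $A$, and $J$ is the stabiliser of $S$. By the previous paragraph this proves the proposition when the $X_L$ are discrete.

In general it follows by two-out-of-three that all the structure maps of the simplicial spectrum $[q]\mapsto\prod_L(H\F_p^{\wedge(X_L)_q})^{A_L}$ are $K(m)$-equivalences. Products of connective spectra commute with geometric realisations, and this concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $d=\dim G$ and let $B$ be the limit in the statement, which can be formed over a tower. There are ring maps $\TR_{G/U}(H\F_p)\to(\Lambda_{Y_U}H\F_p)^{G/U}$. By Theorem \ref{B} the product of the targets has height at most $d-1$, and hence so does $B$.

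By Lemma \ref{dimension} every $A_L$ is a subgroup of some $G/U$. Taking $X_L=Y_U$ we obtain a ring map $B\to\prod_L(\Lambda_{X_L}H\F_p)^{A_L}$. For $d\geq2$ its target is not $K(d-1)$-acyclic, by Propositions \ref{low} and \ref{loday}. For $d=1$ we use that $\pi_0\TR_{A_L}(M)$ depends only on $\pi_0M$. It follows that $\pi_0(\Lambda_{X_L}H\F_p)^{A_L}=\Z/p^{L+1}$, so the unit of $B$ has infinite order. For $d=0$ there is nothing left to prove.
\end{proof}

\appendix
\section{Finite $p$-groups of bounded rank}

\subsection{Vanishing of inflation}

The following argument uses the Koszul complexes of Benson and Carlson \cite{BC}.

\begin{lemma}\label{inflation}
For every $r$ there is an integer $c\geq1$ with the following property. If $\Gamma$ is a finite $p$-group of rank at most $r$ and $\bar\Gamma=\Gamma/\Omega_1(\Gamma)$, then $H^s(\bar\Gamma;V)\to H^s(\Gamma;V)$ is zero for all $s>c$ and all $\F_p[\bar\Gamma]$-modules $V$.
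\end{lemma}

\begin{proof}
By Symonds' theorem \cite{Symonds}, the mod $p$ cohomology rings of the $p$-groups of rank at most $r$ fall into finitely many graded isomorphism classes. So $H^*(\bar\Gamma;\F_p)$ has a homogeneous system of parameters $\zeta_1,\dots,\zeta_q$, with $q\leq r$, in positive even degrees bounded in terms of $p$ and $r$. For the same reason the nilradical of $H^*(\Gamma;\F_p)$ has bounded nilpotence index.

The inflations of the $\zeta_i$ restrict to zero on every elementary abelian subgroup of $\Gamma$, and are thus nilpotent by Quillen's theorem \cite{Quillen}. After replacing the $\zeta_i$ by bounded powers we may assume that they inflate to zero. Let $c\geq1$ bound $\sum_i(|\zeta_i|-1)$.

Let $\mathcal K$ be the tensor product of the cones of the maps $\zeta_i\colon\F_p[-|\zeta_i|]\to\F_p$ in the derived category of $\F_p[\bar\Gamma]$. Its cohomology lies in degrees $0,\dots,c$. It is perfect, because $H^*(\bar\Gamma;\mathcal K)$ is finite-dimensional and $\bar\Gamma$ is a $p$-group. As $\F_p[\bar\Gamma]$ is self-injective, $\mathcal K$ is represented by a complex of projectives in degrees $0,\dots,c$. Thus $H^s(\bar\Gamma;V\otimes\mathcal K)=0$ for $s>c$. Over $\Gamma$ the map $V\to V\otimes\mathcal K$ is split injective. The composite
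\[H^s(\bar\Gamma;V)\longrightarrow H^s(\Gamma;V)\hookrightarrow H^s(\Gamma;V\otimes\mathcal K)\]
factors through $H^s(\bar\Gamma;V\otimes\mathcal K)$, and the lemma follows.
\end{proof}

\subsection{Limits and dimension}

A finite $p$-group of rank at most $r$ has a powerful subgroup of bounded index, and this is a product of at most $r$ cyclic subgroups \cite[Chapter 2]{DDMS}. The order of such a group is therefore bounded in terms of $p$, $r$ and its exponent.

\begin{lemma}\label{limit}
Let $(\Gamma_n)$ be a sequence of powerful finite $p$-groups of rank at most $r$, which has dimension at most $d$ as a collection. After passing to a subsequence, there is a $p$-group $\Omega_\infty$ such that:
\begin{enumerate}[label=(\roman*)]
\item for each $L$ and all large $n$, the group $\Omega_L(\Gamma_n)$ embeds in $\Omega_\infty$;
\item $\Omega_\infty$ has a normal subgroup $(\Z/p^\infty)^{d'}$ of finite index, with $d'\leq d$.
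\end{enumerate}
\end{lemma}

\begin{proof}
In a powerful group the elements of order $p$ generate a subgroup of exponent at most $p^2$ \cite{FA}, and quotients of powerful groups are powerful. Hence $\Omega_L(\Gamma_n)$ has exponent at most $p^{2L}$, and its order is bounded independently of $n$. By a diagonal argument we may assume that for each $L$ it is isomorphic to a fixed group $P_L$ for all large $n$. There are embeddings $P_L\to P_{L+1}$, and we let $\Omega_\infty$ be the union.

This is a locally finite $p$-group whose abelian subgroups have rank at most $r$. By Chernikov's theorem (see \cite[\S1.G]{KW}) it has a normal subgroup $(\Z/p^\infty)^{d'}$ of finite index. Every finite subgroup of $\Omega_\infty$ embeds in some $\Gamma_n$, so $d'\leq d$.
\end{proof}

\begin{lemma}\label{dimension}
Let $\GG$ consist of the finite quotients $G/U$ of a pro-$p$ group $G$. Then $\dim\GG=\dim G$. If $d=\dim G$ is finite, then $G$ is countably based and every $(\Z/p^L)^d$ is a subgroup of a member of $\GG$.
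\end{lemma}

\begin{proof}
By the theorem of Lazard and Lubotzky-Mann, $G$ is analytic if and only if the ranks in $\GG$ are bounded. In that case $G$ has an open normal uniform subgroup $G_0$ of rank $d=\dim G$. The subgroups $G_n=G_0^{p^n}$ are normal and form a basis at the identity, and $G_L/G_{2L}\cong(\Z/p^L)^d$. For all of this see \cite[Chapters 4 and 8]{DDMS}. Thus $\dim\GG\geq d$.

Conversely, suppose that an open subgroup $H$ surjects onto $(\Z/p^L)^{d'}$ with $p^L>[G:G_0]$. The image of $H\cap G_0$ has index less than $p^L$, so it contains $(\Z/p)^{d'}$. Hence $d'\leq d$.
\end{proof}

\phantomsection\end{document}
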